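# Negative energy forces finite-time blow-up for the mass-critical nonlinear Schrödinger equation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every negative-energy $H^1$ solution of the mass-critical nonlinear Schrödinger equation on $\mathbb R^d$ blows up in finite time. No symmetry, decay or restriction on the mass is assumed, and the lifespan is at most $C(M)/|E|$. The proof also applies to Hamiltonian systems and gives an energy criterion for blow-up on flat tori. We then prove a weak form of soliton resolution: every global $H^1$ solution splits into a free wave and finitely many clusters, each with an asymptotic velocity. For the scalar equation, each cluster carries at least the mass of the ground state.

## 1. Introduction

Let $p=2+4/d$. We consider
$$i\partial_tu+\Delta u=F(u),\qquad u:I\times X\to\mathbb C^N,\tag{1.1}$$
where $F_j=\frac2p\partial_{\bar z_j}g$, and $g\in C^2(\mathbb C^N;\mathbb R)$ satisfies $g(\lambda z)=|\lambda|^pg(z)$ for all $\lambda\in\mathbb C$. The main example is $N=1$, $g=-|z|^p$:
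$$i\partial_tu+\Delta u+|u|^{4/d}u=0.\tag{NLS}$$
In general, (1.1) is the mass-critical case of the systems studied by Masaki [Ma], with equal dispersion coefficients. For $d=2$ it contains all five of his cubic normal forms.

The domain $X$ is either $\mathbb R^d$ with $d\ge1$, or a flat torus of dimension $d\le4$. Let $L$ be the length of its shortest closed geodesic, with $L=\infty$ on $\mathbb R^d$. A *solution* is a distributional solution $u\in C(I;H^1)$ with constant mass and energy
$$M(u)=\int|u|^2,\qquad E(u)=\int\mathcal E(u),\qquad \mathcal E(u)=\tfrac12|\nabla u|^2+\tfrac1pg(u).$$
On $\mathbb R^d$, every $H^1$ datum gives a unique maximal solution, and $\|\nabla u(t)\|_2\to\infty$ at any finite endpoint of its lifespan [Ca, Ma]. We write $Q$ for the positive radial solution of $-\Delta Q+Q=Q^{p-1}$.

### Blow-up

It is a long-standing question whether $E(u)<0$ alone forces finite-time blow-up for (NLS) on $\mathbb R^d$. The answer was known to be positive in the following cases:

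- the datum has finite variance, $xu_0\in L^2$ (Glassey [Gl]);
- the datum is radial, or $d=1$ (Ogawa and Tsutsumi [OT1, OT2]);
- the mass is slightly above $\|Q\|_2^2$, given a spectral property verified in low dimensions (Merle and Raphaël [MR]).

For general data it was known that the solution either blows up or is unbounded in $H^1$ as $t\to\infty$ (Nawa [Na]). For radial solutions of systems, [Ma, Theorem 6.2] gives the same alternative and also allows unequal dispersion coefficients. Nguyen and Dinh [ND] obtained finite-time blow-up for radial solutions of one such system.

Yang [Y] and Liu and Yang [LY] recently removed symmetry and decay assumptions for *supercritical* powers with critical Sobolev index $0<s_c\le1/2$. In that range the virial functional is at most $-c\|\nabla u\|_2^2$, and this term absorbs their errors. At the critical power the virial functional is a constant multiple of $E$, so that argument is not available.

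**Theorem 1.** *For every $M>0$ there is $C=C(d,g,M)$ such that every solution of (1.1) on an interval $I$ with $M(u)\le M$ satisfies*
$$E(u)\ge-C\Big(\frac1{|I|}+\frac1{L^2}\Big).\tag{1.2}$$
*In particular:*

*(a) On $\mathbb R^d$, every $H^1$ solution with $E(u)<0$ blows up in finite time in both time directions. Its lifespan has length at most $C/|E(u)|$.*

*(b) On a torus, a solution with $E(u)\le-2C/L^2$ has lifespan at most $2C/|E(u)|$.*

The form of (1.2) is optimal. The first term is dictated by scaling, and spatially constant solutions show that the second is needed. On $\mathbb R^d$, Galilean invariance lets one replace $E$ by $E-|P|^2/(2M(u))$, where $P=\operatorname{Im}\int\bar u\cdot\nabla u$.

For (NLS), part (b) applies to some data of every mass above $\|Q\|_2^2$. The earlier periodic blow-up criteria known to me require symmetry or concentration near a point; see [Ka, OT3].

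### Global solutions

Let $M_{\rm sc}$ be the supremum of all $m$ such that $L^2(\mathbb R^d)$ data of mass at most $m$ give global solutions with uniformly bounded $L^p(\mathbb R^{1+d})$ norm. Small-data theory gives $M_{\rm sc}>0$. For (NLS), Dodson's theorem [Do] gives $M_{\rm sc}=\|Q\|_2^2$.

**Theorem 2.** *Let $u$ be a solution of (1.1) on $[0,\infty)\times\mathbb R^d$. There are $u_+\in H^1$, finitely many (possibly no) distinct velocities $y_j\in\mathbb R^d$, and masses $m_j\ge M_{\rm sc}$ such that*
$$\lim_{t\to\infty}\int\phi(x/t)\,\big|u(t)-e^{it\Delta}u_+\big|^2dx=\sum_jm_j\phi(y_j)\tag{1.3}$$
*for every bounded continuous $\phi$. Moreover,*
$$M(u)=\|u_+\|_2^2+\sum_jm_j,\qquad E(u)\ge\tfrac12\|\nabla u_+\|_2^2+\tfrac18\sum_jm_j|y_j|^2.\tag{1.4}$$

Thus $u$ scatters in $L^2$ outside arbitrarily narrow cones around at most $M(u)/M_{\rm sc}$ rays. No uniform $H^1$ bound is assumed.

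Scattering away from finitely many directions is the *weak soliton resolution conjecture* of Hassell, Jia and Wu [HJW, Conjecture 1.6]. Theorem 2 proves it for global solutions at the mass-critical power, with scattering understood in $L^2$. For related results at other powers, see Tao [T] and Jia [J]. We do not prove that the clusters are solitons.

The analogous decomposition at a finite blow-up time, conjectured by Merle and Raphaël, was recently proved for (NLS) in [MD]. Through the pseudo-conformal transformation, that result yields (1.3) for scalar data of finite variance. For general $H^1$ data the transformed solution has no finite energy. We do not use [MD].

### Method

We use a virial weight that is exactly quadratic near every concentration of mass. At each time it is selected by a finite-dimensional maximization. As a result, the motion, merging and splitting of the concentrations all contribute with a favourable sign. The construction is inspired by Graf's convex function in $N$-body scattering [Gr]. A different mass-adapted multiplier is central to [Y, LY].

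The remaining error is the potential energy in the region of small local mass. We bound its time integral by Strichartz estimates on short intervals, in the spirit of [BGT]. That bound involves only the *square root* of a similar error at a smaller scale. Iterating over scales gives an estimate in terms of mass and energy alone.

## 2. Notation and standard facts

Fix $M>0$. All solutions have mass at most $M$. Through Section 5, constants depend only on $d,g,M$. Write $E=E(u)$, $E_\pm=\max(\pm E,0)$ and $B_r=B(0,r)$. Fix a smooth $\psi$ with $0\le\psi\le1$, equal to $1$ on $B_1$ and supported in $B_2$.

The region of small local mass is
$$\Omega_t(\varepsilon,\ell)=\Big\{x:\int_{B(x,\ell)}|u(t)|^2\le\varepsilon\Big\}.$$
It increases with $\varepsilon$ and decreases with $\ell$.

Put $\mathbf j=2\operatorname{Im}(\bar u\cdot\nabla u)$ and
$$q_u[\phi]=4\sum_{k,l}\partial_k\partial_l\phi\,\operatorname{Re}(\partial_k\bar u\cdot\partial_lu)+\frac8{dp}\Delta\phi\,g(u)-\Delta^2\phi\,|u|^2.$$
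If $\phi$ is smooth and bounded together with its derivatives, the local virial identities are
$$\frac d{dt}\int\phi|u|^2=\int\nabla\phi\cdot\mathbf j,\qquad\frac d{dt}\int\nabla\phi\cdot\mathbf j=\int q_u[\phi].\tag{2.1}$$
The second does not require $\phi$ itself to be bounded. Both follow by mollification. On $\mathbb R^d$ one uses $\nabla u\in L^p_{t,\rm loc}L^p_x$, which comes from the local theory. On a torus one uses $F(u)\in C_tL^2$, which holds since $d\le4$. On an open set where $\nabla^2\phi=2\,\mathrm{Id}$, we have $q_u[\phi]=16\,\mathcal E(u)$.

If $(i\partial_t+\Delta)w=G_1+G_2$ on $\mathbb R^d$, the Strichartz inequality [Ca] states that
$$\|w\|_{L^\infty_tL^2_x}+\|w\|_{L^p_{t,x}}\le C\big(\|w(t_0)\|_2+\|G_1\|_{L^{p'}_{t,x}}+\|G_2\|_{L^1_tL^2_x}\big).\tag{2.2}$$
For a cutoff $\chi$ we have
$$(i\partial_t+\Delta)(\chi u)=\chi F(u)+e_\chi,\qquad e_\chi=2\nabla\chi\cdot\nabla u+(\Delta\chi)u.\tag{2.3}$$
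Balls of radius at most $L/2$ are Euclidean. So (2.2) also applies to $\chi u$ on a torus when $\chi$ is supported in such a ball.

Finally, homogeneity gives $|F(z)-F(z')|\le C(|z|+|z'|)^{p-2}|z-z'|$.

## 3. Potential energy where the local mass is small

The point of the following estimate is that it is linear in $\|\nabla u\|_2$.

**Lemma 3.** *There is $\varepsilon_*\in(0,1]$ with the following property. Let $u$ be a solution on a compact interval $J$, and let $0<r\le L/8$. Let $Z\subset X$ be an $r$-separated set such that $\int_{B(z,2r)}|u(t)|^2\le\varepsilon_*$ for all $z\in Z$ and $t\in J$. Put $Z_\rho=\bigcup_{z\in Z}B(z,\rho)$. Then*
$$\int_J\int_{Z_r}|u|^p\le C\Big(1+\frac{|J|}{r^2}+\frac1r\int_J\|\nabla u\|_{L^2(Z_{3r})}\,dt\Big).$$

*Proof.* By scaling, take $r=1$.

*One ball.* Fix $z\in Z$ and an interval $J'\subset J$. Set
$$a_z=\sup_{J'}\|u\|_{L^2(B(z,2))},\qquad H_z=\int_{J'}\|u\|_{H^1(B(z,2))}\,dt.$$
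We claim that
$$\int_{J'}\int_{B(z,1)}|u|^p\le Ca_z^{p-1}(a_z+H_z).\tag{3.1}$$
We may assume $a_z>0$. Let $r_k=2-2^{-k}$ and $T_k=\int_{J'}\int_{B(z,r_k)}|u|^p$. Choose cutoffs $\chi_k$ equal to $1$ on $B(z,r_k)$ and supported in $B(z,r_{k+1})$, with $\|e_{\chi_k}\|_{L^1(J';L^2)}\le C4^kH_z$.

Given $\kappa>0$, divide $J'$ into at most $1+T_{k+1}/\kappa+C4^kH_z/a_z$ intervals, on each of which
$$\iint_{B(z,r_{k+1})}|u|^p\le\kappa,\qquad\|e_{\chi_k}\|_{L^1L^2}\le a_z.$$
On each of them, (2.2), (2.3) and Hölder's inequality give
$$\|\chi_ku\|_{L^p}\le Ca_z+C\kappa^{(p-2)/p}\|\chi_ku\|_{L^p}.$$
The norm is finite by Sobolev embedding. Fixing $\kappa$ small, we get $\|\chi_ku\|_{L^p}\le Ca_z$. Summing over the intervals gives
$$T_k\le C_1a_z^p(1+T_{k+1})+C4^ka_z^{p-1}H_z.$$
Choose $\varepsilon_*$ with $C_1\varepsilon_*^{p/2}\le1/8$. Since $(T_k)$ is bounded, iteration proves (3.1).

*Summation.* Divide $J$ into at most $1+\int_J\|u\|_{H^1(Z_3)}dt$ intervals $J'$ with $\int_{J'}\|u\|_{H^1(Z_3)}dt\le1$. For $t_0\in J'$, the first identity in (2.1) gives
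$$a_z^2\le\int_{B(z,3)}|u(t_0)|^2+C\int_{J'}\int_{B(z,3)}|u||\nabla u|.$$
These balls have bounded overlap, so $\sum_za_z^2\le C$. Since $a_z\le1$ and $p>2$, (3.1) and Cauchy–Schwarz in $z$ give $\int_{J'}\int_{Z_1}|u|^p\le C$. Summing over $J'$ completes the proof. ∎

## 4. A virial weight adapted to the mass

Call a real function $\varphi$ *$\ell$-flat* if it is smooth, bounded together with its derivatives, and
$$\|\nabla^k\varphi\|_\infty\le c_0\ell^{2-k}\qquad(k=2,3,4).$$
The small constant $c_0=c_0(d)$ is fixed in the next proof. An $\ell$-flat function is $\ell'$-flat for every $\ell'\le\ell$.

**Lemma 4.** *There are $c_1\in(0,1)$ and $C$ with the following property. Suppose that $\varepsilon_*/2\le\varepsilon<\varepsilon+\delta\le\varepsilon_*$, that $0<\ell\le L/2$, and that $\varphi$ is $\ell$-flat. For every solution $u$ on a compact interval there is a continuous function $\Gamma(t)$ with $0\le\Gamma\le C\ell^2$ such that, in distributions,*
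$$\Big(\int\varphi|u|^2-\Gamma\Big)''+4\int_{\Omega_t(\varepsilon,\ell)}|\nabla u|^2\le16E+\frac C{\ell^2}+C\int_{\Omega_t(\varepsilon+\delta,\,c_1\sqrt\delta\,\ell)}|u|^p.\tag{4.1}$$

*Proof.* **Step 1: modifying $\varphi$ in one ball.** Choose a smooth nonincreasing $\omega:[0,\infty)\to[0,1]$ equal to $1$ on $[0,1]$, to $1/2$ on $[4,10]$, and to $0$ on $[16,\infty)$. Put
$$\beta(y)=\int_{|y|^2}^\infty\omega,\qquad b=\beta(0)\ge1.$$
Then $\beta=b-|y|^2$ on $B_1$, $\beta\ge1/2$ on $B_3$, and $\beta=0$ outside $B_4$. Also,
$$0\le\beta\le b-\min(|y|^2,1),\qquad-\nabla^2\beta\le2\omega(|y|^2)\,\mathrm{Id}.$$

Let $0\le\zeta\le1$ be a cutoff equal to $1$ on $B_2$ and supported in $B_3$. For $R\le\ell/8$ and $y=(x-z)/R$, define
$$w_{z,R}(x)=R^2\beta(y)+\zeta(y)\big[\varphi(x)-\varphi(z)-\nabla\varphi(z)\cdot(x-z)\big].$$
This function vanishes outside $B(z,4R)$. Its second term is bounded by $\frac{c_0}2R^2|y|^2\mathbf 1_{|y|\le3}$, and the derivatives of that term of order $k\le4$ are $O(c_0R^{2-k})$. For small $c_0$ we therefore have
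$$\begin{aligned}
&0\le w_{z,R}\le bR^2&&\text{everywhere},\\
&w_{z,R}\le(b-\tfrac18)R^2&&\text{outside }B(z,R/2),\\
&w_{z,R}\ge bR^2-2|x-z|^2&&\text{on }B(z,R).
\end{aligned}\tag{4.2}$$

The matrix $2\,\mathrm{Id}-\nabla^2(\varphi-w_{z,R})$ equals $2\,\mathrm{Id}+\nabla^2\beta(y)$ for $|y|\le2$. It is at least $(1-Cc_0)\mathrm{Id}$ for $|y|\ge2$. For small $c_0$ it is thus bounded and nonnegative everywhere, vanishes on $B(z,R)$, and is at least $\mathrm{Id}$ outside $B(z,4R)$.

**Step 2: the maximization.** Let $k_*=\lceil32bM/\varepsilon_*\rceil$, and fix $\Lambda\ge12$ with $\Lambda^2\varepsilon_*/32>(288+b)M$. Define
$$R_k=\Lambda^{k-k_*}\frac\ell8,\qquad\theta_k=\varepsilon+\frac{k\varepsilon}{16b}.$$
Note that $\theta_{k_*}\ge M$.

A *configuration* is a finite, possibly empty, set of pairs $(z,k)\in X\times\{0,\dots,k_*\}$ whose open balls $B(z,4R_k)$ are pairwise disjoint. We call $k$ the level of the pair. The *gain* of a pair at time $t$ is
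$$\int w_{z,R_k}|u(t)|^2-b\,\theta_kR_k^2.$$
Let $\Gamma(t)$ be the supremum of the total gain over all configurations. By (4.2), $0\le\Gamma\le bM\ell^2$.

A pair with positive gain has mass greater than $\varepsilon$ in its ball. The orbit of $u$ is compact in $L^2$, so the centres of such pairs lie in a compact set independent of $t$. We may therefore restrict the supremum to configurations with at most $M/\varepsilon$ pairs and centres in that set. This family is compact, so the supremum is attained.

By (2.1), the total gains of this family are bounded in $C^2$ as functions of $t$. Hence $\Gamma$ is continuous and semiconvex. It has a second-order Taylor expansion at almost every $t$, with second derivative $\ddot\Gamma(t)$, and $\Gamma''\ge\ddot\Gamma\,dt$ in distributions.

Fix such a time $t$. Choose a maximizing configuration whose pairs all have positive gain, and let $w$ be the sum of its functions $w_{z,R_k}$. The total gain of this fixed configuration touches $\Gamma$ from below at $t$. Thus
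$$\ddot\Gamma(t)\ge\int q_u[w].\tag{4.3}$$

**Step 3: geometry of the maximizer.** Put $r=\sqrt\delta R_0/2=c_1\sqrt\delta\,\ell$, where $c_1=\Lambda^{-k_*}/16$. We claim:

(i) the balls $B(z,4R_k)$ of the maximizer do not meet $\Omega_t(\varepsilon,\ell)$;

(ii) its cores $B(z,R_k)$ cover $X\setminus\Omega_t(\varepsilon+\delta,r)$.

Claim (i) holds because each ball has diameter at most $\ell$ and mass greater than $\varepsilon$.

To prove (ii), suppose that $B(x,r)$ has mass greater than $\varepsilon+\delta$ and that $x$ lies in no core. Call a pair $(z,k)$ of the maximizer *near* if $|x-z|<8R_k$.

If no pair is near, we can add $(x,0)$ to the configuration. By (4.2), its gain is at least
$$(bR_0^2-2r^2)(\varepsilon+\delta)-b\varepsilon R_0^2\ge(b-\tfrac12)\delta R_0^2>0.$$
This contradicts maximality.

Otherwise, let $(z,k)$ be a near pair of largest level, and let $m$ be the mass in $B(x,12R_k)$. This ball contains both $B(z,4R_k)$ and $B(x,r)$. Moreover, $B(x,r)$ does not meet $B(z,R_k/2)$. Since $(z,k)$ has positive gain, (4.2) gives
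$$b\theta_kR_k^2<\int w_{z,R_k}|u|^2\le(bm-\varepsilon/8)R_k^2.$$
Hence $b(m-\theta_{k+1})>\varepsilon/16$. In particular $\theta_{k+1}<M$, so $k<k_*$.

Remove all pairs of level at most $k$, and add $(x,k+1)$. The result is a configuration, because no pair of level greater than $k$ is near. The removed pairs have total gain at most $bMR_k^2$. The new pair has gain at least
$$(bR_{k+1}^2-288R_k^2)\,m-b\theta_{k+1}R_{k+1}^2\ge\Big(\frac{\Lambda^2\varepsilon}{16}-288M\Big)R_k^2>bMR_k^2.$$
This again contradicts maximality, and (ii) follows.

**Step 4: conclusion.** Let $\mathsf H=2\,\mathrm{Id}-\nabla^2(\varphi-w)$. By Steps 1 and 3, $\mathsf H$ is bounded and nonnegative, is at least $\mathrm{Id}$ on $\Omega_t(\varepsilon,\ell)$, and vanishes outside $\Omega_t(\varepsilon+\delta,r)$. Also $|\Delta^2(\varphi-w)|\le CR_0^{-2}\le C\ell^{-2}$. Therefore, pointwise,
$$\begin{aligned}
16\,\mathcal E(u)-q_u[\varphi-w]&=4\,\mathsf H(\nabla u,\nabla u)+\tfrac8{dp}(\operatorname{tr}\mathsf H)\,g(u)+\Delta^2(\varphi-w)|u|^2\\
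&\ge4|\nabla u|^2\mathbf 1_{\Omega_t(\varepsilon,\ell)}-C|u|^p\mathbf 1_{\Omega_t(\varepsilon+\delta,r)}-C\ell^{-2}|u|^2.
\end{aligned}\tag{4.4}$$
Integrating and using (4.3) proves (4.1). ∎

**Remark 5 (local form).** Suppose only that $u\in C_t(L^2\cap L^p\cap H^1_{\rm loc})$ has mass at most $M$ and satisfies $(\int\phi|u|^2)''=\int q_u[\phi]$ for all $\phi\in C_c^\infty$. Let $U$ be a ball containing $\operatorname{supp}\varphi$ and all the sets $X\setminus\Omega_t(\varepsilon,\ell)$. Steps 1–3 are unchanged, and $q_u[\varphi-w]$ vanishes outside $U$ by (i). Integrating (4.4) over $U$ gives (4.1) with two changes: $E$ is replaced by $\int_U\mathcal E(u)$, and the gradient integral is restricted to $U$.

We record two consequences of Lemma 4. Set
$$h(t)=16E_++C\ell^{-2}+C\int_{\Omega_t(\varepsilon+\delta,\,c_1\sqrt\delta\,\ell)}|u|^p.$$
This function does not depend on $\varphi$. Taking $\varphi=0$ and testing against $0\le\eta\in C_c^\infty$ gives
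$$\int\eta\Big(16E_-+4\int_{\Omega_t(\varepsilon,\ell)}|\nabla u|^2\Big)dt\le C\ell^2\|\eta''\|_{L^1}+\int\eta h\,dt.\tag{4.5}$$

Next, let $\operatorname{Lin}_Jf$ be the affine function that agrees with $f$ at the endpoints of $J$. If $G''\le h$ on $J$, then $G-\operatorname{Lin}_JG\ge-|J|\int_Jh$. Applying Lemma 4 to both $\varphi$ and $-\varphi$, we find that $f=\int\varphi|u|^2$ satisfies
$$\sup_J|f-\operatorname{Lin}_Jf|\le C\ell^2+|J|\int_Jh.\tag{4.6}$$

## 5. The a priori estimate and the proof of Theorem 1

**Proposition 6.** *Let $J$ be a compact interval, and let $u$ be a solution on the concentric closed interval of length $\frac32|J|$. If $0<\ell\le\min(|J|^{1/2},L/2)$, then*
$$\frac1{|J|}\int_J\int_{\Omega_t(3\varepsilon_*/4,\,\ell)}|u|^p\le C\big(\ell^{-2}+\ell^{-1}E_+^{1/2}\big),\tag{5.1}$$
$$E_-+\frac1{|J|}\int_J\int_{\Omega_t(\varepsilon_*/2,\,\ell)}|\nabla u|^2\le C\big(\ell^{-2}+E_+\big).\tag{5.2}$$
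*Moreover, if $\varphi$ is $\ell$-flat and $f=\int\varphi|u|^2$, then*
$$\sup_J|f-\operatorname{Lin}_Jf|\le C|J|^2\big(\ell^{-2}+E_+\big).\tag{5.3}$$

*Proof.* By scaling, take $J=[0,1]$, so that $\ell\le1$. For $j\ge0$ define
$$I_j=\big[-\tfrac14+2^{-j-3},\ \tfrac54-2^{-j-3}\big],\qquad\delta_j=2^{-j-4}\varepsilon_*.$$
Starting from $\varepsilon_0=3\varepsilon_*/4$ and $\ell_0=\ell$, put
$$\varepsilon_{j+1}=\varepsilon_j+2\delta_j,\qquad\ell_j'=c_2\sqrt{\delta_j}\,\ell_j,\qquad\ell_{j+1}=c_1\sqrt{\delta_j}\,\ell_j'.$$
The constant $c_2\le1/8$ is chosen below. Note that $\varepsilon_j\le\varepsilon_*$ for all $j$. Set
$$S_j=\int_{I_j}\int_{\Omega_t(\varepsilon_j,\ell_j)}|u|^p,\qquad H_j=E_++\delta_j^{-1}\ell_j^{-2}+S_{j+1}.$$
We will prove that
$$S_j\le C\delta_j^{-3/2}\ell_j^{-1}H_j^{1/2}.\tag{5.4}$$

Apply Lemma 4 with parameters $(\varepsilon_j+\delta_j,\delta_j,\ell_j')$. The corresponding function $h$ satisfies $\int_{I_{j+1}}h\le CH_j$. In (4.5), take $0\le\eta\le1$ equal to $1$ on $I_j$ and supported in $I_{j+1}$, with $\|\eta''\|_1\le C2^j$. This gives
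$$\int_{I_j}\int_{\Omega_t(\varepsilon_j+\delta_j,\,\ell_j')}|\nabla u|^2\le CH_j.\tag{5.5}$$

**Step 1: intervals on which all local masses are almost constant.** For $z\in X$, let
$$\mu_z(t)=\int\psi\big(4(x-z)/\ell_j\big)|u(t,x)|^2dx.$$
The weight becomes $\ell_j'$-flat after multiplication by $c\,\ell_j^2$, with $c=c(d)$. By (4.6), for every interval $J'\subset I_j$ and every $z$,
$$\sup_{J'}|\mu_z-\operatorname{Lin}_{J'}\mu_z|\le Cc_2^2\delta_j+C\ell_j^{-2}|J'|\int_{J'}h.$$
Fix $c_2$ so that the first term is at most $\delta_j/8$.

Divide $I_j$ into consecutive intervals on which the second term equals $\delta_j/8$, allowing it to be smaller on the last one. By Cauchy–Schwarz,
$$\sum_{J'}\Big(|J'|\int_{J'}h\Big)^{1/2}\le CH_j^{1/2}.$$
So there are at most $C\delta_j^{-1/2}\ell_j^{-1}H_j^{1/2}$ intervals.

Divide each of them into $\lceil2M/\delta_j\rceil$ equal pieces. Since $0\le\mu_z\le M$, the affine interpolant varies by at most $\delta_j/2$ on each piece. We obtain at most $C\delta_j^{-3/2}\ell_j^{-1}H_j^{1/2}$ pieces, and on each of them *every* $\mu_z$ has oscillation at most $\delta_j$.

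**Step 2: applying Lemma 3.** Let $r=\ell_j/32$, and take a maximal $r$-separated subset of $X$. Given a piece $J''$, let $Z$ consist of those points $z$ of this subset for which $B(z,r)$ meets $\Omega_t(\varepsilon_j,\ell_j)$ at some time $t\in J''$.

At such a time $\mu_z\le\varepsilon_j$. By Step 1, the mass in $B(z,\ell_j/4)$ is then at most $\varepsilon_j+\delta_j\le\varepsilon_*$ throughout $J''$. Hence Lemma 3 applies. Since $3r+\ell_j'\le\ell_j/4$, we also have, for all $t\in J''$,
$$\Omega_t(\varepsilon_j,\ell_j)\subset Z_r,\qquad Z_{3r}\subset\Omega_t(\varepsilon_j+\delta_j,\ell_j').$$
Summing Lemma 3 over the pieces gives
$$S_j\le C\delta_j^{-3/2}\ell_j^{-1}H_j^{1/2}+C\ell_j^{-2}+C\ell_j^{-1}\int_{I_j}\|\nabla u\|_{L^2(\Omega_t(\varepsilon_j+\delta_j,\ell_j'))}\,dt.$$
Cauchy–Schwarz and (5.5) now prove (5.4).

**Step 3: iteration.** Put
$$Y_j=1+\frac{\ell_j^2S_j}{1+\ell E_+^{1/2}}.$$
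Since $\ell_{j+1}=c_1c_2\delta_j\ell_j$, inequality (5.4) gives
$$Y_j\le C\delta_j^{-5/2}Y_{j+1}^{1/2}\le C\,8^j\,Y_{j+1}^{1/2}.$$
Hence $Y_0\le Y_n^{2^{-n}}\prod_{j<n}(C8^j)^{2^{-j}}$. The sequence $(Y_n)$ is bounded, because $u\in L^p([-\frac14,\frac54]\times X)$. Letting $n\to\infty$ gives $Y_0\le C$, with $C$ independent of that bound. This is (5.1), even with the time integral taken over the larger interval $I_0$.

Finally, apply (4.5) and (4.6) with $\varepsilon=\varepsilon_*/2$ and $\delta=\varepsilon_*/4$. The bound just proved, used at the scale $c_1\sqrt\delta\,\ell$, gives $\int_{I_0}h\le C(\ell^{-2}+E_+)$. This yields (5.2) and (5.3). ∎

**Proof of Theorem 1.** Suppose $E<0$. For every $\tau<\frac23|I|$, we can apply (5.2) with $|J|=\tau$ and $\ell=\min(\tau^{1/2},L/2)$. It gives $|E|\le C(\tau^{-1}+L^{-2})$, which proves (1.2). Statements (a) and (b) follow. ∎

## 6. Global solutions

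From now on $X=\mathbb R^d$. The pseudo-conformal transformation will send $t=\infty$ to a finite time $s=0$. We first prove two lemmas about the approach to that time.

### 6.1. Local convergence at a final time

For $s_0\in[-1,0)$ put
$$\mathcal De(s)=\int_{s_0}^se^{i(s-s')\Delta}e(s')\,ds',\qquad\|e\|_*^2=\int_{s_0}^0|s|\,\|e(s)\|_2^2\,ds.$$

**Lemma 7.** *Let $K$ be a compact subset of a closed unit ball. Let $0<\kappa\le1$ and $K^\kappa=\{y:\operatorname{dist}(y,K)\ge\kappa\}$. If each $e(s)$ is supported in $K$ and $\|e\|_*<\infty$, then*
$$\|\mathcal De\|_{L^p([s_0,0)\times K^\kappa)}+\sup_s\|\mathcal De(s)\|_{L^2(K^\kappa)}\le C_d\,\kappa^{-d-2}\|e\|_*.$$
*Moreover, $\mathcal De(s)$ converges in $L^2(K^\kappa)$ as $s\uparrow0$.*

*Proof.* For $s\in[-2^{-n},-2^{-n-1})$, let $P(s)$ be the Fourier multiplier $\psi(\xi/\nu_n)$, where $\nu_n=\kappa2^n/8$.

*Low frequencies.* If $0\le\tau\le|s|$, then $|2\tau\xi|\le\kappa/2$ on the support of this multiplier. For $|y|\ge\kappa$, integration by parts therefore bounds the kernel of $e^{i\tau\Delta}P(s)$ by
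$$C\nu_n^d(\nu_n|y|)^{-d-1}\le C\kappa^{-1}|s|\,|y|^{-d-1}.$$
By Young's inequality, $e^{i\tau\Delta}P(s)e(s)$ has norm at most $C\kappa^{-d-2}|s|\|e(s)\|_2$ in both $L^2(K^\kappa)$ and $L^p(K^\kappa)$. Integrating in $s$ gives the required bound for $\mathcal D(Pe)$.

*High frequencies.* The local smoothing estimate [KPV] states that
$$\int_{\mathbb R}\|e^{is\Delta}\phi\|_{L^2(K)}^2ds\le C\int|\xi|^{-1}|\hat\phi|^2d\xi.$$
Consequently,
$$\int_{-1}^0\|(1-P(s))e^{is\Delta}\phi\|_{L^2(K)}^2\frac{ds}{|s|}\le C\sum_n2^n\int_{|\xi|\ge\nu_n}\frac{|\hat\phi|^2}{|\xi|}\,d\xi\le\frac C\kappa\|\phi\|_2^2.$$
By duality,
$$\Big\|\int e^{-is\Delta}(1-P(s))e(s)\,ds\Big\|_2\le C\kappa^{-1/2}\|e\|_*.$$
Applying this to time truncations of $e$ gives the $L^\infty L^2$ bound. Combined with (2.2), it gives the $L^p$ bound for the Duhamel integral without the restriction $s'<s$. The Christ–Kiselev lemma [CK] says that an integral operator bounded from $L^2_s$ to $L^p_s$, with $p>2$, remains bounded when this restriction is imposed.

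Convergence as $s\uparrow0$ is clear when $e$ vanishes near $s=0$. The general case follows by density. ∎

Suppose that $v\in C([s_0,0);H^1_{\rm loc})$ solves (1.1) and that $\chi$ is supported in a closed unit ball. With $e_\chi$ formed from $v$, (2.3) reads
$$\chi v(s)=e^{i(s-s_0)\Delta}(\chi v(s_0))-i\mathcal D\big(\chi F(v)\big)-i\mathcal De_\chi.\tag{6.1}$$
Lemma 7 and (2.2) give the following criterion.

> **(C)** If $\chi F(v)\in L^{p'}([s_0,0)\times\mathbb R^d)$ and $\|e_\chi\|_*<\infty$, then $\chi v(s)$ converges as $s\uparrow0$, in $L^2$ outside any neighbourhood of $\operatorname{supp}\nabla\chi$.

**Lemma 8.** *There is $\varepsilon_{**}\in(0,\varepsilon_*/2]$ with the following property. Let $v$ be as above, and let $B=B(y_0,2r)$ with $r\le1/2$. Suppose that*
$$\sup_s\|v(s)\|_{L^2(B)}^2\le\varepsilon_{**},\qquad\int_{s_0}^0|s|\,\|\nabla v\|_{L^2(B)}^2\,ds<\infty.$$
*Then $v\in L^p([s_0,0)\times B(y_0,r))$, and $v(s)$ converges in $L^2(B(y_0,r/2))$ as $s\uparrow0$.*

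*Proof.* Fix $s_1\in(s_0,0)$. Put $r_k=(2-2^{-k})r$ and $T_k=\int_{s_0}^{s_1}\int_{B(y_0,r_k)}|v|^p$. Choose cutoffs $\chi_k$ equal to $1$ on $B(y_0,\frac{r_k+r_{k+1}}2)$ and supported in $B(y_0,r_{k+1})$, with $\|e_{\chi_k}\|_*\le C'4^k$. Here $C'$ may depend on $v$ and $r$, but not on $k$ or $s_1$.

Given $\theta>0$, divide $[s_0,s_1]$ into at most $1+T_{k+1}/\theta$ intervals $J'$ with $\int_{J'}\int_{B(y_0,r_{k+1})}|v|^p\le\theta$. Use (6.1) from the left endpoint of $J'$, and Lemma 7 with $\kappa=2^{-k-2}r$. This gives
$$\|v\|_{L^p(J'\times B(y_0,r_k))}\le C\big(\varepsilon_{**}^{1/2}+\theta^{1/p'}\big)+C'2^{(d+2)k}\|\mathbf 1_{J'}e_{\chi_k}\|_*,$$
where $C=C(d,g)$. Since $p>2$, summing the $p$-th powers gives
$$T_k\le C\big(\varepsilon_{**}^{p/2}+\theta^{p-1}\big)\big(1+T_{k+1}/\theta\big)+C'2^{(d+4)pk}.$$
Choose $\theta$ and then $\varepsilon_{**}$ so that the coefficient of $T_{k+1}$ is at most $2^{-(d+4)p-1}$. Since $(T_k)$ is bounded, iteration bounds $T_0$ independently of $s_1$. The convergence follows from (C). ∎

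### 6.2. Proof of Theorem 2

Constants may now depend on $u$, and after Step 1 also on the parameter $A$ chosen there. The order of Steps 1–3 follows the propagation estimates of $N$-body scattering theory [Gr, De].

Let $J_n=[2^n,2^{n+2}]$ for $n\ge0$. For fixed $c\in(0,1]$, Proposition 6 gives
$$\int_{J_n}\int_{\Omega_t(3\varepsilon_*/4,\,c2^{n/2})}|u|^p\le C_c2^{n/2},\qquad\int_{J_n}\int_{\Omega_t(\varepsilon_*/2,\,2^{n/2})}|\nabla u|^2\le C2^n.\tag{6.2}$$

**Step 1: little mass has large velocity.** For $R\ge1$, let $f_R(t)=\int(1-\psi(x/R))|u|^2$. If $2^n\le R$, then (5.3) gives
$$\sup_{J_n}|f_R-\operatorname{Lin}_{J_n}f_R|\le C4^n/R^2.$$
Let $\sigma_n$ be the slope of the chord of $f_R$ over $[2^n,2^{n+1}]$. Then $|\sigma_{n+1}-\sigma_n|\le C2^n/R^2$, and $|\sigma_0|\le C/R$ by (2.1). Summing, we get $f_R(t)\le f_R(1)+Ct/R$ for $1\le t\le R$. Thus
$$\limsup_{t\to\infty}\int_{|x|\ge At}|u(t)|^2\le C/A\qquad(A\ge2).\tag{6.3}$$

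Let $A$ be any number so large that the mass in $\{|x|\ge At/4\}$ is at most $\varepsilon_*/2$ for all large $t$. For such $t$,
$$\{|x|\ge At/2\}\subset\Omega_t(\varepsilon_*/2,\ell)\qquad\text{whenever }\ell\le At/4.\tag{6.4}$$
Together with (6.2), this gives
$$\int_{J_n}\int_{|x|\ge At/2}|u|^p\le C2^{n/2},\qquad\int_{J_n}\int_{|x|\ge At/2}|\nabla u|^2\le C2^n.\tag{6.5}$$

**Step 2: an exterior Morawetz estimate.** Define
$$v(s,y)=t^{d/2}e^{-it|y|^2/4}u(t,ty),\qquad s=-1/t\in[-1,0).$$
Then $v$ solves (1.1) and belongs to $C_s(L^2\cap L^p\cap H^1_{\rm loc})$. We have
$$|v|^2dy=|u|^2dx,\qquad|v|^pdy\,ds=|u|^pdx\,dt,\qquad|s|\,ds=t^{-3}dt.$$
The small-mass regions of $v$ are $\Omega_s^v(\varepsilon,\ell)=t^{-1}\Omega_t(\varepsilon,t\ell)$.

Let $\Phi(y)$ be smooth, and affine in $|y|$ for large $|y|$. Then $\Theta=\Phi-y\cdot\nabla\Phi$ is constant near infinity. Put
$$\mathcal M(t)=\int\nabla\Phi(x/t)\cdot\mathbf j\,dx+\int\Theta(x/t)|u|^2dx.$$
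We differentiate using (2.1), $\nabla\Theta=-(\nabla^2\Phi)y$, and
$$\nabla_yv=t^{d/2+1}e^{-it|y|^2/4}\big(\nabla u-\tfrac i2yu\big).$$
Completing the square gives
$$\mathcal M'(t)=t^{-3}\int q_v[\Phi]\,dy.\tag{6.6}$$

If $\Phi\in C_c^\infty$ and $G=\int\Phi|v|^2$, then $\mathcal M=\partial_t(tG)$ and $\mathcal M'=t^{-3}\partial_s^2G$. So (6.6) shows that $v$ satisfies the virial identity required in Remark 5.

Now choose $\Phi$ radial and convex, zero on $B_{A/2}$, and uniformly convex on $\{A\le|y|\le2A\}$. Then
$$|\mathcal M(t)|\le C\big(1+\|\nabla u(t)\|_{L^2(|x|\ge At/2)}\big).$$
By (6.5), $\mathcal M$ is bounded along a sequence $t\to\infty$. The terms in (6.6) containing $g(v)$ and $|v|^2$ are integrable on $[1,\infty)$, by (6.5) and conservation of mass. The gradient term is nonnegative. Hence
$$\int_{-1}^0|s|\int_{A\le|y|\le2A}\big(|\nabla v|^2+|v|^p\big)\,dy\,ds<\infty.\tag{6.7}$$

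**Step 3: the limiting velocity distribution.** Let $\varphi\in C_c^\infty(B_A)$ be $1$-flat, and consider the bounded function
$$f(s)=\int\big(|y|^2\psi(y/A)-\varphi(y)\big)|v|^2dy.$$
We have
$$\Big(\int|y|^2\psi(y/A)|v|^2\Big)''=16\int_{B_A}\mathcal E(v)+O\Big(1+\int_{A\le|y|\le2A}\big(|\nabla v|^2+|v|^p\big)\Big).$$

For large $n$, put $s_n=-2^{-n}$ and $\tilde J_n=[s_n,s_{n+2}]$. Apply Remark 5 to $v$ on $\tilde J_n$, with
$$U=B_A,\qquad\varepsilon=\varepsilon_*/2,\qquad\delta=\varepsilon_*/4,\qquad\ell=2^{-n/2}.$$
This is allowed by (6.4). On subtracting, the terms $16\int_{B_A}\mathcal E(v)$ cancel, and we obtain
$$(f+\Gamma_n)''\ge4\int_{B_A\cap\Omega_s^v(\varepsilon_*/2,\,2^{-n/2})}|\nabla v|^2-h_n\qquad\text{on }\tilde J_n.\tag{6.8}$$
Here $0\le\Gamma_n\le C2^{-n}$ and, for a fixed $c>0$,
$$h_n=C2^n+C\int_{\Omega_s^v(3\varepsilon_*/4,\,c2^{-n/2})}|v|^p+C\int_{A\le|y|\le2A}\big(|\nabla v|^2+|v|^p\big).$$
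By (6.2) and (6.7), the numbers $\gamma_n=2^{-n}\big(1+\int_{\tilde J_n}h_n\big)$ are summable.

By (6.8), $f$ is within $C\gamma_n$ of a convex function on $\tilde J_n$. Thus the increments $d_n=f(s_{n+1})-f(s_n)$ satisfy
$$d_{n+1}\ge\tfrac12d_n-C\gamma_n.$$
Their negative parts are therefore summable. Since $f$ is bounded, $f(s_n)$ converges. The oscillation of a convex function on $\tilde J_n$ is at most a constant times its oscillation on $\{s_n,s_{n+1},s_{n+2}\}$. Hence $f(s)$ converges as $s\uparrow0$.

Comparing with the case $\varphi=0$, we see that $\int\varphi|v(s)|^2$ converges. Since $A$ can be arbitrarily large, this holds for every $\varphi\in C_c^\infty$. By (6.3), there is a measure $\mu$ of total mass $M(u)$ such that
$$|v(s)|^2dy\to\mu\qquad\text{against all bounded continuous functions.}$$

We also extract a gradient estimate from (6.8). Choose $0\le\vartheta\in C_c^\infty((-1,-\frac14))$ with $\sum_{n\in\mathbb Z}\vartheta(2^ns)=1$ for $s<0$. Put $\eta_n(s)=|s|\vartheta(2^ns)$. Then $\|\eta_n''\|_1\le C$. Any sum of consecutive $\eta_n$ satisfies the same bound, because it is linear away from the two ends of its support. Testing (6.8) against $\eta_n$ and summing over large $n$ gives
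$$\sum_n\int\eta_n(s)\int_{B_A\cap\Omega_s^v(\varepsilon_*/2,\,2^{-n/2})}|\nabla v|^2\,dy\,ds<\infty.\tag{6.9}$$

**Step 4: the free wave.** Let $\Sigma=\{y_j\}$ be the finite set of points with $m_j:=\mu(\{y_j\})\ge\varepsilon_{**}$.

If $y\notin\Sigma$, choose $r\le1/2$ with $\mu(\overline{B(y,3r)})<\varepsilon_{**}$, and take $A>|y|+2$. For $s$ near $0$, the mass of $v(s)$ in $B(y,3r)$ is at most $\varepsilon_{**}$. For large $n$, the region of integration in (6.9) therefore contains $B(y,2r)$, and Lemma 8 applies.

Consequently, for every compact $K\subset\mathbb R^d\setminus\Sigma$,
$$\int_{-1}^0\int_K\big(|s||\nabla v|^2+|v|^p\big)<\infty,\qquad v(s)\text{ converges in }L^2(K).\tag{6.10}$$
The local limits define $v^*\in L^2$. We have $v(s)\rightharpoonup v^*$ and
$$\mu=|v^*|^2dy+\sum_jm_j\delta_{y_j}.$$
It follows that $|v(s)-e^{is\Delta}v^*|^2dy\to\sum_jm_j\delta_{y_j}$.

Let $e^{it\Delta}u_+$ be the free solution whose pseudo-conformal transform is $e^{is\Delta}v^*$. This gives (1.3) and the mass identity in (1.4). With the unitary Fourier transform,
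$$|v^*(y)|^2=2^{-d}|\hat u_+(y/2)|^2.\tag{6.11}$$

**Step 5: the lower bound on the masses.** Suppose that $m_j<M_{\rm sc}$. Choose $r\le1/8$ so that $\overline{B(y_j,8r)}$ contains no other point of $\Sigma$ and has $\mu$-measure less than $M_{\rm sc}$. Put
$$\chi=\psi\big((\cdot-y_j)/r\big),\qquad\tilde\chi=\psi\big((\cdot-y_j)/(4r)\big).$$
In this step, spacetime norms are taken over $[s_0,0)\times\mathbb R^d$, and we let $s_0\uparrow0$.

We first show that $\|\mathcal De_\chi\|_{L^p}\to0$. By (6.10), both $\|e_\chi\|_*$ and $\|e_{\tilde\chi}\|_*$ tend to zero. The function $(\chi-\tilde\chi)v$ is supported away from $\Sigma$, so it lies in $L^p$ and converges in $L^2$. Formula (6.1) for $\chi-\tilde\chi$ then shows that
$$\|\mathcal De_\chi-\mathcal De_{\tilde\chi}\|_{L^p}\to0.$$
Lemma 7 controls $\mathcal De_\chi$ on $\{|y-y_j|\ge3r\}$ and $\mathcal De_{\tilde\chi}$ on $\{|y-y_j|\le3r\}$. The assertion follows.

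By (6.10) we also have $\|\chi F(v)-F(\chi v)\|_{L^{p'}}\to0$. Thus $V=\chi v$ satisfies
$$V=e^{i(s-s_0)\Delta}V(s_0)-i\mathcal DF(V)+\varrho,\qquad\|\varrho\|_{L^p}\to0.$$
Let $W$ be the exact solution with $W(s_0)=V(s_0)$. By the definition of $M_{\rm sc}$, the norm $\|W\|_{L^p}$ is bounded uniformly for $s_0$ near $0$. The continuous function $a(s)=\|V-W\|_{L^p([s_0,s]\times\mathbb R^d)}$ satisfies
$$a(s)\le\|\varrho\|_{L^p}+C\big\||W|^{p-2}(V-W)\big\|_{L^{p'}([s_0,s]\times\mathbb R^d)}+Ca(s)^{p-1}.$$
Divide $[s_0,0)$ into a bounded number of intervals on which $C\|W\|_{L^p}^{p-2}\le1/2$. On such an interval with left endpoint $\sigma$,
$$a(s)\le2\|\varrho\|_{L^p}+C'a(\sigma)+2Ca(s)^{p-1}.$$
For $s_0$ close enough to $0$, induction over the intervals and continuity give $a\le C''\|\varrho\|_{L^p}$.

Hence $V\in L^p$, and so $\chi F(v)\in L^{p'}$. By (C), $v(s)$ converges in $L^2$ near $y_j$. This contradicts $m_j>0$. Therefore $m_j\ge M_{\rm sc}$.

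**Step 6: the energy inequality.** With $\beta$ as in Section 4, let $\phi_R(x)=R^2(b-\beta(x/R))$. This weight equals $|x|^2$ on $B_R$ and satisfies $\nabla^2\phi_R\le2\,\mathrm{Id}$. For $R=AT$ and $0\le t\le T$, (2.1) gives
$$\Big(\int\phi_R|u|^2\Big)''\le16E+C\int_{|x|\ge At}|u|^p+CR^{-2}.$$
By (6.5), the middle term has integral $O(T^{1/2})$ over $[0,T]$. By dominated convergence, $\int\phi_R|u|^2$ and its time derivative at $t=0$ are $o(T^2)$ and $o(T)$ respectively.

Integrating twice, dividing by $T^2$ and letting $T\to\infty$ gives $\int\phi_A\,d\mu\le8E$. Letting $A\to\infty$ and using (6.11), we obtain
$$4\|\nabla u_+\|_2^2+\sum_jm_j|y_j|^2=\int|y|^2d\mu\le8E.$$
Thus $u_+\in H^1$, and (1.4) holds. ∎
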